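\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\sj}{\mathsf j}
\newcommand{\ep}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Tp}{\operatorname{Tr}_{\rm pv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\rightline{Claude. Autonomous unpublished manuscript}
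\begin{center}
{\LARGE\bf Screening and oscillation\\[2mm]
in the two--dimensional Coulomb gas}
\end{center}

\begin{abstract}
\noindent
We prove Jancovici's prediction that the decay of the pair correlation of the two--dimensional one--component plasma turns from non--oscillatory to oscillatory at inverse temperature $\beta=2$. For $\beta\ne2$ in a neighbourhood of $2$, the infinite--volume correlation has Ornstein--Zernike asymptotics, with a mass that is real for $\beta<2$ and non--real for $\beta>2$. We compute the mass and the amplitude as $\beta\to2$. The proof represents the plasma as a fermionic field theory with a local interaction and a summable propagator. Gram bounds that survive both decoupling and exponential weights then control the structure factor at complex momenta, beyond its first poles.
\end{abstract}

\section{Introduction}

At high temperature, the screening cloud around a charge in a plasma has a fixed sign. At lower temperatures it is expected to form shells of alternating sign; the change is known as the Kirkwood transition \cite{Ki}. For the two--dimensional one--component plasma, with Boltzmann factor $\prod_{i<j}|z_i-z_j|^\beta$, Jancovici \cite{Ja} predicted in 1981 that it occurs at $\beta=2$. There the gas is the Ginibre process \cite{Gi}, whose truncated pair correlation is $h(r)=-e^{-r^2}$. He found that the first correction in $\beta-2$ decays more slowly than this and has the sign of $\beta-2$ at large $r$. Simulations support the prediction \cite{CLWH}. No finite number of terms can prove it, because the expansion is not uniform in $r$.

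Hyperuniformity and the DLR equations are known at all temperatures \cite{Le1,Le2}. The closest result to ours is that of Boursier and Lebl\'e \cite{BL}. For $\beta\le2$ they prove exponential decay of correlations, uniqueness of the Gibbs state among processes with controlled fluctuations, and existence of the infinite--volume limit. They also justify the Debye--H\"uckel approximation as $\beta\to0$. Jancovici's prediction concerns both sides of $\beta=2$, and it requires the leading asymptotic term of $h$, not an upper bound. We determine this term.

We use the principle of Salmhofer and Wieczerkowski \cite{SW}: extract only the lines needed for connectedness, and keep the others in a determinant whose Gram constant is not affected by the extraction. At first sight it does not apply. The Ginibre process is a free fermion state, but the perturbation $(\beta-2)\log|z-z'|$ is not summable, and for $\beta<2$ it is not stable. We remove the first obstacle by adding a second spinor component, which turns the long--range part into a local current--current interaction. We remove the second by using the holomorphy of the first component.

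The poles that govern the decay lie at momenta of size $|\log|\beta-2||^{1/2}$, where all orders of perturbation theory are comparable. To reach them we put exponential weights into the Gram bound. A parity argument then shows that everything is small except for one ladder, and this ladder is asymptotically of rank one.

Section 2 states the results. In Section 3 we construct the fermionic theory and the infinite--volume limit, and in Section 4 we locate the poles. Section 5 relates the proof to other work. Two lemmas on determinants are proved in the appendices. The reader needs Grassmann integration, the Mayer expansion for polymers, and basic facts on trace ideals \cite{Si}.

\section{The setup and the main result}

\subsection{The plasma}

We place $N$ particles on the torus $\bC/(L\bZ+iL\bZ)$ with $L^2=\pi N$, so the density is $1/\pi$. Let $g$ be the mean--zero solution of $-\Delta g=2\pi(\delta-L^{-2})$. The Gibbs measure has density proportional to $e^{-\beta H}$, where $H=\sum_{i<j}g(z_i-z_j)$. We write its two--point correlation function as $\pi^{-2}(1+h_N(z-z'))$, and put
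\[
\ep=\beta-2 .
\]

\begin{theorem}\label{th1}
There is $\ep_0>0$ such that for $|\ep|<\ep_0$, $h_N$ converges locally uniformly, as $N\to\infty$, to an integrable radial function $h$ on $\bC$. The Taylor series of $h$ in $\ep$ converges to $h$, uniformly on $\bC$.
\end{theorem}

\subsection{The decay of the pair correlation}

Let $K_0$ be the modified Bessel function, $K_0(x)\sim(\pi/2x)^{1/2}e^{-x}$.

\begin{theorem}\label{th2}
There is $\ep_1>0$ with the following property. Let $0<|\ep|<\ep_1$, and let $\sigma>1$ solve $|\ep|e^\sigma=\sigma$. Then there are $m,A\in\bC$ and $\delta>0$, with $\re m>0$, such that
\begin{equation}\label{main}
h(r)=\re\big[A\,K_0(mr)\big]+O\big(e^{-(\re m+\delta)r}\big)\qquad(r\to\infty).
\end{equation}
If $\beta<2$, then $m$ and $A$ are real, and
\[
\frac{m^2}4=\sigma+O(\sigma^{-1/2}),\qquad
A=\frac{2\sigma}{\ep}\big(1+O(\sigma^{-1/2})\big).
\]
If $\beta>2$, then
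\[
\frac{m^2}4=\sigma+i\pi+O(\sigma^{-1/2}),\qquad
A=\frac{4\sigma}{\ep}\big(1+O(\sigma^{-1/2})\big).
\]
In particular, $h(r)<0$ for all large $r$ if $\beta<2$, and $h$ changes sign at arbitrarily large $r$ if $\beta>2$.
\end{theorem}

The implicit constant in \eqref{main} may depend on $\beta$; the others do not. Thus the decay is Gaussian at $\beta=2$, but exactly exponential at every nearby temperature, with rate $\re m\sim2\,|\log|\beta-2||^{1/2}$.

Below, $L$ is large, and $c$ denotes absolute positive constants that may change from line to line.

\section{The expansion for the effective interaction}

\subsection{Free fermions in a magnetic field}

Let $D=\db+z/2$ and $D^*=-\partial+\bar z/2$, so that $[D,D^*]=1$. Both commute with the magnetic translations
\[
(T_y\psi)(z)=e^{i\im(z\bar y)}\psi(z-y).
\]
We work in $L^2(\bC)$ or, on the torus, in $\cH_\theta=T_\theta\cH_0$, $\theta\in[0,L)^2$. Here $\cH_0$ consists of the locally square integrable functions fixed by $T_L$ and $T_{iL}$. Let $P$ be the orthogonal projection on $\ker D$, $G=(DD^*)^{-1}$, and $S=D^*G$. Then $DS=1$, $SD=1-P$, and
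\[
\cD=\begin{pmatrix}1&D^*\\ D&0\end{pmatrix}
\quad\text{has the inverse}\quad
\cS=\begin{pmatrix}P&S\\ S^*&-G\end{pmatrix}.
\]
In the plane, $P(z,z')=\pi^{-1}e^{i\im(z\bar z')}e^{-|z-z'|^2/2}$ and, with $\zeta=z-z'$,
\begin{equation}\label{kernel}
\cS(z,z')=P(z,z')\begin{pmatrix}1&1/\zeta\\ -1/\bar\zeta&-E(|\zeta|^2)\end{pmatrix},
\qquad E(x)=\int_0^\infty\frac{e^{-t}\,dt}{x+t}.
\end{equation}
To verify this, check $DS=1$, $PS=0$ and $D^*G=S$ at $z'=0$. The torus kernels are sums over lattice images. In particular,
\begin{equation}\label{images}
P(z,z)=\frac1\pi+\sum_{\lambda\ne0}p_\lambda(z),\qquad
p_\lambda(z)=\frac{\omega_\lambda}\pi\,e^{-|\lambda|^2/2}e^{z\bar\lambda-\bar z\lambda},\quad|\omega_\lambda|=1,
\end{equation}
where $\lambda\in L\bZ+iL\bZ$. Hence $\dim\ker D=N$.

Fix a smooth cutoff function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $\cS^r$ be \eqref{kernel} multiplied by this function of $|\zeta|/r$, and put
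\[
C=\cS-\cS^1 .
\]
The kernel of $C$ is smooth, and equals that of $\cS$ at distances $\ge1$. We partition the plane or torus into rectangular \emph{cells} $\Delta$ with sides in $[1,2]$.

\subsection{Gram estimates}

An argument $x$ of a kernel includes a spinor index, and $\re x$ is the real part of its position. A kernel has Gram constant $\gamma$ if it is an inner product of vectors of norm at most $\gamma$.

\begin{lemma}\label{gram}
$C$ has a Gram constant $\gamma_C\ge1$ independent of $L$ and $\theta$. In the plane, for all $\mu\ge0$,
\[
\big|\det\big(C(x_i,x'_j)\big)_{i,j\le n}\big|
\le\big(c\,e^{c\mu+\mu^2/2}\big)^n
\exp\Big(-\mu\min_{\pi\in S_n}\sum_i|\re x_i-\re x'_{\pi(i)}|\Big).
\]
\end{lemma}

\begin{proof}
Define the Sobolev space $H^2(\Delta)$ by magnetically translating $\Delta$ to the origin. Point evaluations are uniformly bounded on it. By \eqref{kernel}, $C$ maps $H^2(\Delta')^*$ to $H^2(\Delta)$ with norm at most $c\,e^{cd-d^2/2}$, where $d$ is the distance of the centres. Schur's test on the direct sum of these spaces gives the first statement.

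Let $\phi$ be a $1$--Lipschitz function of $\re x$. Multiply the blocks by $e^{\mu\phi(\Delta)-\mu\phi(\Delta')}$, with $\phi$ evaluated at the centres, and absorb the remaining factors into the evaluation vectors. The same test shows that $e^{\mu\phi}Ce^{-\mu\phi}$ has squared Gram constant $c\,e^{c\mu+\mu^2/2}$. By Kantorovich duality, we can choose $\phi$ so that $\sum_i(\phi(x_i)-\phi(x_i'))$ is the minimum in the statement. Now apply Gram's inequality.
\end{proof}

Let $\mu_C$ be the Grassmann Gaussian measure with $\int\psi\bar\psi\,d\mu_C=C$, and let $\wick F=\mu_{-C}*F$. All our polynomials are \emph{neutral}: each monomial contains as many $\psi$ as $\bar\psi$. If $F$ has antisymmetric kernels $F_j$ of degree $j$, put
\[
|F|_1=\sum_{j\ge0}\varrho^j\!\int|F_j|,\qquad
|F|_\infty=\sum_{j\ge1}\varrho^j\max_i\sup_{x_i}\int|F_j|\prod_{l\ne i}dx_l,
\]
and $\|F\|=|F|_1+|F|_\infty$. This norm is submultiplicative. By Gram's inequality, convolution with $\mu_{\pm C}$ costs a shift of $\varrho$ by $\gamma_C$. We take $\varrho=3\gamma_C$ unless stated otherwise. For $p\ge2$, the truncated expectations of $\mu_C$ satisfy
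\begin{equation}\label{tree}
|\langle F_1;\dots;F_p\rangle|\le(p-2)!\;c^{p-1}\,|F_1|_1\prod_{q=2}^p|F_q|_\infty .
\end{equation}
This is the estimate of \cite[Theorem 3 and Section 3.5]{SW}, with the tree rooted at $F_1$ and all fields integrated. It holds because the interpolation matrices of the tree formula are positive with unit diagonal, so that the Gram constant stays $\gamma_C$. Its proof does not distinguish sums from integrals.

\subsection{A local form of the Coulomb interaction}

Let $a,b$ be smooth complex functions, compactly supported in the planar case. Put
\[
\cA=\begin{pmatrix}0&b\\ a&0\end{pmatrix},\qquad K=\cA\cS,\qquad
\cS_\cA=(\cD-\cA)^{-1}=\cS(1-K)^{-1}.
\]
We show in Appendix \ref{appB} that $K$ lies in the Schatten class of order $3$. Let $\Tp K^2$ be the limit as $r\to0$ of $\int_{|z-z'|>r}\operatorname{tr}K(z,z')K(z',z)$. On the torus, write
\[
a=a_0+\db u,\qquad b=b_0+\partial v,\qquad\varphi=u+v,
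\]
with constants $a_0,b_0$ and mean--zero functions $u,v$. Define
\begin{equation}\label{ren}
J(\cA)={\det}_3(1-K)\,\exp\Big(\Tr\varphi P-\tfrac12\Tp K^2+\tfrac1\pi\int ab\Big).
\end{equation}
By \eqref{images}, $\Tr\varphi P$ is a linear functional of $(a,b)\in L^2$ whose norm tends to $0$ as $L\to\infty$. We omit it in the plane.

Let $s_1,\dots,s_N$ be an orthonormal basis of $\ker D$ in $\cH_\theta$. The functions $s^a_j=e^ue^{a_0D^*}s_j$ form a basis of $\ker(D-a)$. Explicitly,
\begin{equation}\label{basis}
s_j^a(z)=e^{u(z)+|a_0|^2/2+i\im(a_0\bar z)}\,s_j(z-a_0).
\end{equation}

\begin{lemma}\label{anomaly}
On the torus,
\[
J(\cA)=\det\big(\langle s_i^{\bar b},s_j^a\rangle\big)\,
\exp\Big(Na_0b_0-\frac1{8\pi}\int\big(\nabla(u-v)\big)^2\Big).
\]
\end{lemma}

\begin{proof}
See Appendix \ref{appA}.
\end{proof}

Let $\Psi,\bar\Psi$ be two--component Grassmann fields and $\rho=\Psi_1\bar\Psi_1$. For a product $O$ of densities $\rho(z)$ and smeared fields, put
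\[
\langle O\rangle_\cA=J(\cA)\int O\,d\mu_{\cS_\cA}.
\]
The Taylor series of $\langle O\rangle_\cA$ in $\cA$ is the Wick expansion of $\int Oe^{(\bar\Psi,\cA\Psi)}d\mu_\cS$, in which the loops consisting of only one or two vertices $\cA$ are given by the exponent in \eqref{ren}. A loop through two vertices with disjoint supports keeps its usual value.

Let $|\cA|_\Delta$ be the $C^1$ norm of $\cA$ on the $2$--neighbourhood of $\Delta$, and $|\cA|^2=\sum_\Delta|\cA|_\Delta^2$.

\begin{lemma}\label{detbound}
Let $\cA$ be supported in $M\ge1$ cells. Let $e_l,e'_l\in L^2$, $l\le r$, vanish within distance $3/2$ of $z_1,\dots,z_n$. Then
\begin{align*}
\Big|\Big\langle\prod_i\rho(z_i)\prod_l(e_l,\Psi)(\bar\Psi,e'_l)\Big\rangle_\cA\Big|
\le{}& e^{c(|\cA|^2+M+n+r)}\prod_l\|e_l\|_2\|e'_l\|_2\\
&\times\prod_{i<j,\ |z_i-z_j|\le1/40}\big(4|z_i-z_j|\big)^{1/4}.
\end{align*}
In particular, the expectation extends to an entire function of $\cA$.
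\end{lemma}

\begin{proof}
See Appendix \ref{appB}.
\end{proof}

We identify a function $\Phi$ of finite point configurations with
\[
\sum_n\frac1{n!}\int\Phi^\natural(z_1,\dots,z_n)\prod_i\rho(z_i)\,dz,\qquad
\Phi^\natural(z)=\sum_{I\subset\{1,\dots,n\}}(-1)^{n-|I|}\Phi(z_I).
\]
For a determinantal process, the Gaussian integral of this expression is the mean of $\Phi$. If $\Phi$ depends only on the points in some set, then $\Phi^\natural$ is supported there. The identification is multiplicative for functions that depend on disjoint sets.

Let $0<\ell\le1/40$. Let $\chi$ be a fixed smooth radial probability density, rescaled to have support in $|z|\le\ell/2$, and put $\chi_y=\chi(\cdot-y)$. By Newton's theorem,
\[
V=\chi*\chi*\log|\cdot|-\log|\cdot|
\]
vanishes for $|z|\ge\ell$, and $0\le V(z)\le-\log(4|z|)$ for $|z|\le\ell$. On the torus, $g=\chi*\chi*g+V+\text{const}$. Let $\xi$ be complex white noise, $\bE\,\xi(z)\bar\xi(z')=\delta(z-z')$. Put
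\[
a=t\,\chi*\xi,\qquad b=t\,\chi*\bar\xi,\qquad t^2=-\pi\ep/4,
\]
\[
Z_\theta(f)=\bE\,\Big\langle e^{-\ep\sum_{i<j}V(z_i-z_j)}\prod_i(1+f(z_i))\Big\rangle_\cA .
\]
By Lemma \ref{detbound}, this is analytic near $\ep=0$ for bounded $f$; it is even in $t$.

\begin{lemma}\label{rep}
For $\ep$ near $0$, the mean of $\prod_i(1+f(z_i))$ in the plasma equals the average over $\theta$ of $Z_\theta(f)/Z_\theta(0)$.
\end{lemma}

\begin{proof}
Let $\Theta=\det(s_j(z_i))$ for $\theta=0$. We first recall that $|\Theta|^2e^{2H}$ is a periodic function of $\sum z_i$ (see \cite{Fo}). Indeed, $e^{-g(z)}$ is a constant times $e^{-|z|^2/2N}$ times the modulus of the Weierstrass sigma function. Since $\Theta$ is antisymmetric, $|\Theta|e^H$ is the modulus of an entire function times $e^{-|\sum z_i|^2/2N}$. It is periodic, hence bounded. By Liouville's theorem it is constant on each hyperplane $\sum z_i=\text{const}$.

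By analyticity we may take $\ep<0$. Then $b=\bar a$, and $(\cS_\cA)_{11}$ is the orthogonal projection on $\ker(D-a)$. The variables $\varphi=2\re u$, $\im u$ and $a_0$ are independent, being determined by the divergence, the curl and the mean of $\xi$. The covariance of $\varphi$ is $-\ep\,\chi*\chi*g$. Lemma \ref{anomaly} and \eqref{basis} therefore give
\[
Z_\theta(f)=\text{const}\cdot\bE\Big[e^{2N|a_0|^2}\int|\Theta(z-\theta-a_0)|^2e^{-\ep H(z)}\prod_i(1+f(z_i))\,dz\Big],
\]
with a constant independent of $f$ and $\theta$. So $Z_\theta(0)$ does not depend on $\theta$, and averaging over $\theta$ replaces $|\Theta|^2$ by a multiple of $e^{-2H}$.
\end{proof}

\subsection{The effective interaction}

For a finite set $Y$, let $\vartheta_Y$ be the indicator of its $4$--neighbourhood, convolved with a fixed radial mollifier of radius $1$. Define
\[
\psi^Y=C[\cD,\vartheta_Y]\psi,\qquad\bar\psi^Y=\bar\psi[\vartheta_Y,\cD]C .
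\]
The commutator is a multiplication operator supported at distances between $3$ and $5$ from $Y$. If $\cD\psi=0$ on the support of $\vartheta_Y$, then $\vartheta_Y\psi=\cS[\cD,\vartheta_Y]\psi$, so $\psi^Y=\psi$ within distance $2$ of $Y$. Consequently, if $\operatorname{dist}(Y,Y')>11$, and $z,z'$ are within distance $2$ of $Y,Y'$ respectively, then
\begin{equation}\label{reproduce}
\int\psi^Y(z)\,\bar\psi^{Y'}(z')\,d\mu_C=\cS(z,z').
\end{equation}
We write $\psi^y$ for $\psi^{\{y\}}$. The first--order vertex is
\begin{equation}\label{vertex}
I_y(\Psi)=-\frac\pi4\int\chi_y\bar\Psi_2\Psi_1\int\chi_y\bar\Psi_1\Psi_2
-\frac12\iint V(z-z')\,\chi_y\big(\tfrac{z+z'}2\big)\rho(z)\rho(z').
\end{equation}

\begin{lemma}\label{effective}
As a formal series in $\ep$, and up to terms of third order in $f$, $Z_\theta(f)=\int e^Wd\mu_C$, where
\[
W=\sum_{n\ge0}\ep^n\int dy\,\Big(W_{n,y}+f(y)W'_{n,y}+\tfrac12f(y)\int dy'f(y')W''_{n,y,y'}\Big).
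\]
The coefficients are neutral polynomials with the following properties.
\begin{enumerate}
\item[(a)] Their degrees are at most $4n$, $4n+2$ and $4n+4$, respectively. Their fields, and $y'$, lie within distance $c(n+1)$ of $y$. Their norms are at most $B^{n+1}$, where $B=c\,\ell^{-8}$.
\item[(b)] As $L\to\infty$ their kernels converge locally uniformly, and uniformly in $\theta$. The limits are covariant under rotations and magnetic translations. In the limit, $\partial_{\re y}^3W'_{n,y}$ also satisfies (a).
\item[(c)] $W_{0,y}=0$. Up to terms of lower degree, $\mu_C*W_{1,y}$ equals $I_y(\psi^y)$ and $\mu_C*W'_{0,y}$ equals $\psi_1^y(y)\bar\psi_1^y(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ consist of interaction points $y_i$ and at most two source points. Take complex parameters $\tau_i$ and independent standard complex Gaussians $\xi_i$, and put
\[
a=\sum_i(-\pi\tau_i/4)^{1/2}\xi_i\chi_{y_i},\qquad
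b=\sum_i(-\pi\tau_i/4)^{1/2}\bar\xi_i\chi_{y_i},
\]
\[
\Phi=\exp\Big(-\sum_i\tau_i\sum_{j<l}V(z_j-z_l)\chi_{y_i}\big(\tfrac{z_j+z_l}2\big)\Big)
\prod_{\text{sources }y}\ \sum_j\delta(z_j-y).
\]
Let $\partial_\tau=\prod_i\partial_{\tau_i}|_{\tau=0}$ and $\mathfrak m(Y)=\partial_\tau\bE\langle\Phi\rangle_\cA$. By Wick's rule for $\xi$, the series of $Z_\theta(f)$ is the integral of $\mathfrak m(Y)$ over unordered $Y$, with weight $\ep\,dy$ for interaction points and $f(y)\,dy$ for sources.

\emph{Factorization.} Call $Y$ a polymer if it is connected by steps of length at most $11$. For a polymer put $\eta=\cD\psi^Y$, $\bar\eta=\bar\psi^Y\cD$, and
\begin{equation}\label{activity}
\cI_Y(\psi)=e^{-(\bar\eta,\cS\eta)}\,
\partial_\tau\bE\big\langle\Phi\,e^{(\bar\eta,\Psi)+(\bar\Psi,\eta)}\big\rangle_\cA .
\end{equation}
The source terms shift $\Psi$ by $\cS\eta=\psi^Y$. So $\cI_Y$ is the sum of all partial contractions of the vertices of $Y$, with $\psi^Y$ and $\bar\psi^Y$ on the uncontracted legs. An interaction point has at most four legs, and a source two. For general $Y$, sort the lines of the Wick expansion according to whether they stay in one connected component $Y_q$. By \eqref{reproduce},
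\[
\mathfrak m(Y)=\int\prod_q\wick{\cI_{Y_q}}\,d\mu_C .
\]
Thus $Z_\theta(f)$ is the integral of the partition function of a hard--core polymer gas with commuting activities $\wick{\cI_Y}$. We define $W$ as its logarithm. The Mayer series gives (c), and the degrees and ranges in (a).

\emph{The activities.} Let $Y$ have $n$ points, $n_\Delta$ of them in $\Delta$. For $y_i\in\Delta$ take $|\tau_i|\le c_0\ell^8/n_\Delta$, with $c_0$ small. We have $\|\chi\|_{H^3}^2\le c\ell^{-8}$. So $|\cA|^2$ is bounded by a sum, over occupied cells, of independent nonnegative quadratic forms in the $\xi_i$, each of trace at most $cc_0$. For $c_0$ small, the factor $e^{c|\cA|^2}$ in Lemma \ref{detbound} thus has mean at most $2^n$.

Also $\sum_i|\tau_i|\chi_{y_i}\le1/4$. Hence the last product in Lemma \ref{detbound} cancels the exponential in each term of $\Phi^\natural$. The sum and integral over the density insertions then cost $e^{cn}$.

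The kernel of $\cD C$ is smooth and has range $1$. Hence $\eta=\int e_x\psi(x)\,dx$, where $x$ ranges over a set of area $cn$, $\|e_x\|_2\le c$, and $e_x$ vanishes within distance $2$ of $Y$. Before the $\tau$--derivatives are taken, the kernel of degree $2r$ of the second factor in \eqref{activity} is therefore bounded by $e^{c(n+r)}/r!^2$. Both factors have norm at most $e^{cn}$, for any fixed $\varrho$. Cauchy's estimate gives
\begin{equation}\label{actbound}
\|\wick{\cI_Y}\|\le(c\ell^{-8})^n\prod_\Delta n_\Delta^{n_\Delta}.
\end{equation}
With one point fixed, there are at most $c^n$ possible families $(n_\Delta)$. Each corresponds to a set of unordered configurations of measure at most $c^n/\prod n_\Delta!$. So the integral of \eqref{actbound} over the other points is at most $(c\ell^{-8})^n$.

\emph{The logarithm.} We use the Koteck\'y--Preiss criterion in the form \cite[Theorem 1]{Ue}. Suppose the absolute weights of the polymers $Y'$ incompatible with $Y$, multiplied by $e^{|Y'|}$, integrate to at most $|Y|$, for every $Y$. Then the Mayer series converges absolutely, and the clusters rooted at $Y$ contribute at most $e^{|Y|}$ times the weight of $Y$. We apply this with norms in place of absolute values, with $|\ep|=1/B$, and with point masses of a small constant size at pinned sources. This gives the norm bounds, after enlarging $c$.

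\emph{The limit.} The same construction works in the plane. It does not involve the cells, so it is covariant; rotations act on the second spinor component by a phase. Each kernel is a finite sum of Feynman integrals over a bounded region. In such a region the torus propagator differs from the planar one by a smooth term tending to $0$, uniformly in $\theta$. This gives convergence.

Finally, $\partial_{\re y}$ acts on $W'_{n,y}$ as the generator of magnetic translations. This derivation commutes with Wick ordering and, on neutral polynomials, with all translations. For a polymer containing $0$, its first three powers replace up to three of the $e_x$ by functions of norm at most $cn^3$ with the same support. The choice of these $e_x$ is paid for by doubling $\varrho$. So \eqref{actbound} persists, and the Leibniz rule completes (b).
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

Write $W'_y=\sum\ep^nW'_{n,y}$, and similarly $W''_{y,y'}$. The first two derivatives of $\log Z_\theta(f)$ at $f=0$ are
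\[
\sum_p\frac1{p!}\langle W'_y;W;\dots;W\rangle,\qquad
\sum_p\frac1{p!}\Big(\langle W''_{y,y'};W;\dots;W\rangle+\langle W'_y;W'_{y'};W;\dots;W\rangle\Big),
\]
with $p$ copies of $W|_{f=0}$. By \eqref{tree} and Lemma \ref{effective}, these series converge for complex $|\ep|\le1/(cB^2)$, with bounds independent of $L,\theta,y,y'$. The same holds for the second series integrated against any $f(y')$ with $|f|\le1$, so it also converges in $L^1(dy')$.

Each Taylor coefficient is a finite sum of connected Feynman integrals with lines $C$. By dominated convergence it tends to its planar value, locally uniformly and uniformly in $\theta$. The planar values are invariant under translations and rotations.

Lemma \ref{rep} expresses the correlation functions of the plasma through these series near $\ep=0$. At fixed $N$ they are real analytic in $\beta>0$, so the identity holds on the whole interval of convergence. The limit of the first series is therefore the density $1/\pi$, and that of the second is $\pi^{-2}h(y-y')$. Take $\ell=1/40$. \qed

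\section{The poles of the structure factor}

From now on we work in the plane, $|\ep|$ is small, and
\[
s=\sqrt\sigma,\qquad\ell=1/\sigma .
\]
The function $h$ does not depend on $\ell$. We keep $\ell$ fixed when expanding in $\ep$. The series above still converge, since $|\ep|=\sigma e^{-\sigma}$ and $B=c\sigma^8$. We study
\[
\hat h(k)=\int h(y)e^{ik\re y}dy,\qquad k=p+i\kappa,\quad0\le\kappa\le2s+2,
\]
by continuation from real $k$.

\subsection{The Schwinger--Dyson equation}

Let $\omega(F)$ be the coefficientwise limit of $\int Fe^Wd\mu_C/\int e^Wd\mu_C$, and put $\su(F)=\omega(\wick F)$. Now let the argument of $\psi(x)$ also specify whether the field is barred. For a nonempty neutral list $x=(x_1,\dots,x_n)$, we write $\su(x)$ for $\su(\psi(x_1)\cdots\psi(x_n))$. Let $\partial_{x_i}$ denote contraction with $\psi(x_i)$. Integration by parts gives
\begin{equation}\label{SD}
\su(x)=\su(R_x),\qquad R_x=\mu_C*\big(e^{-W}\partial_{x_1}\cdots\partial_{x_n}e^W\big).
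\end{equation}
Let $\sv$ and $\dot R_x$ be the derivatives of $\su$ and $R_x$ at $f=0$ in the direction $e^{ik\re y}$. They exist at each order in $\ep$ for all complex $k$, because $C$ has Gaussian decay. From here on $f=0$. Then $\sv(1)=0$ and
\begin{equation}\label{lin}
\sv=\cR\sv+\sj,\qquad(\cR\sv)(x)=\sv(R_x),\quad\sj(x)=\su(\dot R_x).
\end{equation}
Expanding $R_x$ and $\dot R_x$ gives $\cR=\sum_{j\ge1}\ep^j\cR_j$ and $\sj=\sum_{j\ge0}\ep^j\sj_j$.

We have $h=h_0+h_1$, where
\begin{equation}\label{split}
h_0(y)=\pi^2\omega(W''_{0,y}),\qquad\hat h_1(k)=\pi^2\,\sv(\mu_C*W'_0).
\end{equation}
In \eqref{split} the subscripts of $W'$ and $W''$ are positions. Both $h_0$ and $h_1$ are radial.

\subsection{Parity and weighted norms}

Let $t_1\le\dots\le t_n$ be the real parts of a list $x$. Let $o_x(t)\in\{0,1\}$ be the parity of the number of $t_i<t$. Put
\[
w'(x)=\exp\Big(-\frac\kappa8\int o_x(t)\,dt\Big),\qquad
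w(x)=e^{-\kappa t_1}w'(x),\qquad\|\sv\|_\kappa=\sup_x\frac{|\sv(x)|}{w(x)}.
\]
A line that carries the whole weight $e^{-\kappa t_1}$ costs $e^{\kappa^2/2}\approx\ep^{-2}$, so second--order terms would not be small. The factor $w'$ reduces this cost.

\begin{lemma}\label{small}
Let $\cR'=\cR-\ep\cR_1$. Then $|\su(x)|\le w'(x)$ and
\[
\|\cR'\|_\kappa\le e^{-\sigma/4+cs},\qquad\|\sj-\sj_0\|_\kappa\le e^{11\sigma/16+cs}.
\]
At fixed $\ep$, $\|\sj\|_\kappa=O(|k|^{-3})$ as $|p|\to\infty$, uniformly in $\kappa$.
\end{lemma}

\begin{proof}
The bracket in \eqref{SD} is a sum over partitions of $\{1,\dots,n\}$, with one factor $W$ for each block. Mark one element in each block, and compensate by $1/d=\int_0^1r^{d-1}dr$ for a block of size $d$. This gives
\[
\sum_{\emptyset\ne Q\subset\{1,\dots,n\}}\pm\int_{[0,1]^Q}dr\,
\prod_{i\notin Q}\Big(\sum_{q\in Q}r_q\partial^{(q)}_{x_i}\Big)\prod_{q\in Q}\partial_{x_q}W,
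\]
where $\partial^{(q)}$ acts on the $q$th factor. Each vertex now has one explicit line to $x$. The other derivatives produce two determinants, one for each type of field, in which the $r_q\le1$ merely multiply Gram vectors. The convolution with $\mu_C$ produces a third determinant.

At order $\ep^j$ the vertices have at most $4j$ fields in total. Hence $n\le4j$, and there are at most $4j$ lines. There are at most $c^j$ ways to choose $Q$, the orders of the vertices, and the role of each field. Fix such a choice and all positions. Let $x'$ be the list of uncontracted fields, and $t'_1$ its smallest real part.

For each determinant, choose a pairing that attains the minimum in Lemma \ref{gram}. Together with the explicit lines, these pairings form a graph. Let $|e|$ be the horizontal length of a line $e$, and $\nu(t)$ the number of lines crossing $\re z=t$. Let $e_*$ be the explicit line of the vertex containing the leftmost field of $x'$. We claim that
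\begin{equation}\label{parity}
\frac{w(x')}{w(x)}\le\exp\Big(c\kappa j+\frac\kappa8\sum_e|e|+\frac{3\kappa}4|e_*|\Big).
\end{equation}
Indeed, the logarithm of the left side is at most
\[
\kappa\int\Big(1_{t_1'<t<t_1}+\tfrac18o_x(t)-\tfrac18o_{x'}(t)\Big)dt .
\]
Outside a set of $t$ of measure $cj$, each vertex lies on one side of $t$. Since the vertices are even, $\nu\equiv o_x+o_{x'}$ modulo $2$ for such $t$. If $t'_1<t<t_1$, then $o_x=0$ and $e_*$ crosses $t$. The integrand is then $7/8$ for odd $\nu\ge1$, and $1$ for even $\nu\ge2$. In both cases it is at most $\nu/8+3/4$. For the other $t$ it is at most $\nu/8$. This proves \eqref{parity}.

Apply Lemma \ref{gram} with $\mu=\kappa/8$, and integrate the position of each vertex using its explicit line and Lemma \ref{effective}(a). Up to a total factor $e^{csj}$, the line $e_*$ costs $e^{(7\kappa/8)^2/2}$ and every other line costs $e^{(\kappa/8)^2/2}$. Since $\kappa^2/2\le2\sigma+cs$,
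\[
\|\cR_j\|_\kappa\le e^{csj}\,e^{(48+4j)\sigma/32}.
\]
Multiplying by $|\ep|^j$ and summing over $j\ge2$ gives the bound on $\cR'$.

For the weight $w'$, the term with $e_*$ is absent from \eqref{parity}, and $x'$ may be empty. The bound at order $j$ is then $e^{csj+j\sigma/8}$. So \eqref{SD} is a contraction, and $|\su|\le w'$.

In $\sj_j$ one vertex is a $W'_{n,y}$, with a factor of modulus $e^{-\kappa\re y}$. The proof of \eqref{parity} applies with $\re y$ in place of $t'_1$, and with $e_*$ the explicit line of this vertex. There are at most $4j+2$ lines. Hence
\[
\|\sj_j\|_\kappa\le e^{cs(j+1)}e^{(50+4j)\sigma/32},
\]
and we sum over $j\ge1$. For the last statement, integrate by parts three times in $\re y$ and use Lemma \ref{effective}(b).
\end{proof}

By Lemma \ref{effective}(a) and $|\su|\le1$, we have $|h_0(y)|=O(e^{-\sigma|y|/c})$. This rate is much larger than $2s+2$, so $h_0$ belongs to the error term in \eqref{main}.

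\subsection{The ladder}

Since $\sv(1)=0$, $\cR_1\sv$ vanishes except on lists of two fields, and it involves only the quartic vertex \eqref{vertex}. Put $Z=\operatorname{diag}(1,s)$ and
\[
(\cE\sv)(z,z')=Z\,\sv\big(\psi^0(z)\bar\psi^0(z')\big)\,Z,\qquad|z|,|z'|\le\ell .
\]
This lies in the space of continuous $2\times2$ matrix functions $\Gamma(z,z')$, which we give the supremum norm. Translation by $y$ multiplies $\sv$ by $e^{ik\re y}$. By Lemma \ref{effective}(c), therefore, $\cR_1\sv=\cB\cE\sv$. Here $\cB\Gamma$ is obtained by contracting two legs of $I_y(\psi^y)$ with $x$, evaluating the other two on the translate of $Z^{-1}\Gamma Z^{-1}$, and integrating against $e^{ik\re y}dy$. Sharing the weight equally between the two lines gives
\begin{equation}\label{crude}
\|\cB\|\le e^{\kappa^2/4+cs},\qquad\|\sj_0\|_\kappa\le e^{\kappa^2/4+cs}.
\end{equation}
Moreover $\|\cE\|\le e^{cs}$, since $\psi^0$ only involves fields within distance $5$ of $0$.

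With $\cG=(1-\cR')^{-1}$ and $\cT=\ep\,\cE\cG\cB$, equation \eqref{lin} gives
\begin{equation}\label{solution}
\sv=\cG\sj+\ep\,\cG\cB\,(1-\cT)^{-1}\cE\cG\sj .
\end{equation}
For real $k$ all the series converge absolutely, so \eqref{split} and \eqref{solution} give the true $\hat h_1$. The variable $k$ enters only through $e^{ik\re y}$. By the uniform bounds above, every factor in the resulting formula for $\hat h_1$, except $(1-\cT)^{-1}$, is analytic in the strip and continuous up to the real axis. So is $\cT$.

\begin{lemma}\label{ladder}
Let $\lambda(k)=\ep\,e^{-k^2/4}/\sigma$, $n_\pm=(1,\pm1)^T$ and $\Gamma_0=n_-n_-^T$. There is a projection $\Pi$ onto $\bC\Gamma_0$, independent of $k$ and of norm at most $c$, such that for $|\kappa-2s|\le2$,
\[
\|\cT+\lambda(k)\Pi\|\le\frac cs|\lambda(i\kappa)|,\qquad
\Big\|\cE\cG\sj+\frac1\pi e^{-k^2/4}\Gamma_0\Big\|\le\frac cs\,e^{\kappa^2/4}.
\]
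For $0\le\kappa\le2s-2$, $\|\cT\|\le1/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{small} and \eqref{crude}, we may replace $\cG$ by $1$ and $\sj$ by $\sj_0$. In $\cE\cB$ and $\cE\sj_0$, the region $|y|\le11$ contributes at most $e^{cs}$, which is negligible. For $|y|>11$ both lines equal $\cS$, by \eqref{reproduce}. This part of $\cE\cB$ has norm at most $s^ce^{\kappa^2/4}$, which proves the last statement.

Let $|\kappa-2s|\le2$. The measure $|P(0,y)|^2e^{-\kappa\re y}dy$ has mass $e^{\kappa^2/4}/\pi$. It is a Gaussian of unit width centred at $-s+O(1)$, so the region $|y+s|>s/2$ is negligible. In the remaining region, \eqref{kernel} gives
\[
Z\cS(0,y)Z=P(0,y)\big(n_-n_+^T+O(q)\big),\qquad
Z\cS(y,0)Z=P(y,0)\big(n_+n_-^T+O(q)\big),
\]
with $q=(1+|y+s|)/s$. Moving the endpoints by at most $\ell$, and the phases of the translation, cause relative errors $O(\ell s)=O(1/s)$. The second term of \eqref{vertex} has mass $O(\ell^2)=O(\sigma^{-2})$, and also goes into the error.

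Evaluating one neutral pair of legs of $\bar\Psi_2\Psi_1\bar\Psi_1\Psi_2$ by the rule $\Psi_i\bar\Psi_j\mapsto M_{ij}$ gives
\[
M_{22}\bar\Psi_1\Psi_1-M_{12}\bar\Psi_1\Psi_2-M_{21}\bar\Psi_2\Psi_1+M_{11}\bar\Psi_2\Psi_2
=\bar\Psi\,(\adj M)\,\Psi .
\]
In our case $M=Z^{-1}[\Gamma]Z^{-1}$. Here $[\Gamma]$ is the constant matrix obtained by averaging the diagonal entries of $\Gamma$ against $\chi(z)\chi(z')$, and the other entries against $\chi(z)\delta(z-z')$. We have $\adj M=\sigma^{-1}Z\adj[\Gamma]\,Z$ and $n_+^T\adj[\Gamma]\,n_+=n_-^T[\Gamma]n_-$. Thus the main term of $\cT\Gamma$ is
\[
-\frac{\pi\ep}{4\sigma}\,\big(n_-^T[\Gamma]n_-\big)\,\Gamma_0\int|P(0,y)|^2e^{ik\re y}dy
=-\lambda(k)\,\Pi\Gamma,
\]
where $\Pi\Gamma=\frac14(n_-^T[\Gamma]n_-)\Gamma_0$. Since $n_-^Tn_-=2$, $\Pi\Gamma_0=\Gamma_0$. The same computation with the vertex $\rho=-\bar\Psi_1\Psi_1$ gives the formula for $\cE\sj_0$.
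\end{proof}

\subsection{Proof of Theorem \ref{th2}}

Define $\kappa_1>0$ by $\kappa_1^2/4=\sigma+1/32$. Note that $|\lambda(k)|=e^{(\kappa^2-p^2)/4-\sigma}$. If $\kappa\le\kappa_1$ and $|p|\ge1/2$, then $|\lambda|\le e^{-1/32}$. By Lemma \ref{ladder}, $(1-\cT)^{-1}$ is uniformly bounded there, and also for $\kappa\le2s-1$. In particular $\hat h_1=O(|k|^{-3})$ as $|p|\to\infty$.

In the rectangle $|p|\le1$, $|\kappa-2s|\le2$, we have $\cT=-\lambda(\Pi+O(1/s))$. So $\cT$ has a simple eigenvalue
\[
\Lambda(k)=-\lambda(k)e^{\alpha(k)},\qquad\alpha\text{ analytic},\quad\alpha=O(1/s),
\]
with spectral projection $\Pi+O(1/s)$. The rest of $\cT$ has norm $O(|\lambda|/s)$. By Cauchy's estimate, $\alpha'$ and $\alpha''$ are $O(1/s)$ for $|p|\le1/2$, $|\kappa-2s|\le1$.

The terms of $W'_0$ of positive order in $\ep$ contribute at most $e^{-\sigma+cs}\|\sv\|_\kappa$ to \eqref{split}. The term of order zero contributes $\pi^2(\cE\sv)_{11}(0,0)$. Hence, in the smaller rectangle and for $\kappa\le\kappa_1$,
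\begin{equation}\label{pole}
\hat h_1(k)=-\pi e^{-k^2/4}\,\frac{\Lambda(k)\,(1+O(1/s))}{1-\Lambda(k)}+\text{an analytic function}.
\end{equation}
The poles are the solutions $k_n=p_n+i\kappa^{(n)}$ of
\[
-k^2/4+\alpha(k)=\sigma+i\pi n,\qquad n\text{ even if }\ep<0,\quad n\text{ odd if }\ep>0 .
\]
The derivative of the left side is $-is+O(1)$. So it is injective, and each $n$ gives at most one pole, which is simple. By Rouch\'e's theorem, the admissible $n$ with $|n|\le1$ do give poles with $\kappa^{(n)}<\kappa_1$.

We now show that these are the lowest poles. All poles lie on the curve
\[
(\kappa^2-p^2)/4+\re\alpha(p+i\kappa)=\sigma .
\]
Implicit differentiation gives $\kappa'(p)=O(1/s)$ and $\kappa''(p)=(1+O(1/s))/(2s)>0$. Since $h$ is real, the set of poles is invariant under $k\mapsto-\bar k$, and this forces $k_{-n}=-\bar k_n$. Also, $|p_n|$ increases with $|n|$. By strict convexity, $\kappa^{(n)}$ increases strictly with $|n|$.

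Put $m=-ik_0$ if $\ep<0$, and $m=-ik_1$ if $\ep>0$. In the first case $m$ is real. In both cases $m^2/4$ has the stated value. At the pole, $e^{-k^2/4}=-(\sigma/\ep)(1+O(1/s))$. So by \eqref{pole}, $\hat h_1$ has there the same residue as
\[
\frac{2\pi A_0}{k^2+m^2},\qquad A_0=\frac{2\sigma}\ep\big(1+O(1/s)\big).
\]
This is the planar Fourier transform of $A_0K_0(mr)$. For $\ep<0$, $A_0$ is real, and we put $A=A_0$. For $\ep>0$, the pole $k_{-1}$ gives the complex conjugate term, and we put $A=2A_0$.

Choose $\mu=\re m+\delta<\kappa_1$ below all other poles. Subtract the one or two pole terms from $\hat h_1$, and add the multiple of $(k^2+4\kappa_1^2)^{-1}$ that restores the decay at infinity. The remainder $F(k)$ is even, analytic for $|\im k|\le\mu$, and $O((1+|k|)^{-3})$.

The corresponding radial function on the plane has Fourier transform $F(\sqrt{k^2+q^2})$ at the momentum $(k,q)$. For real $q$ we have $|\im\sqrt{k^2+q^2}|\le|\im k|$. So in the inversion integral we can shift $k$ by $\pm i\mu$, which shows that this function is $O(e^{-\mu r})$. So are $h_0$ and $K_0(2\kappa_1r)$. This proves \eqref{main}. The statements on the sign follow from the asymptotics of $K_0$, since $A<0$ for $\ep<0$, while $A\ne0$ and $\im m\ne0$ for $\ep>0$. \qed

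\section{Discussion}

Near its first poles, $\hat h(k)$ behaves like $-\pi e^{-k^2/4}/(1+\ep e^{-k^2/4}/\sigma)$. For $\ep>0$ the denominator cannot vanish at imaginary $k$, and this is the reason for the oscillation. The poles recede to infinity as $\beta\to2$. Thus the correlation length is singular at $\beta=2$, although $h(r)$ is analytic in $\beta$ at every $r$. In Lemma \ref{ladder} the direct and exchange terms contribute equally, so summing ring diagrams alone would miss a factor $2$ in $\lambda$.

Several ingredients have earlier sources. Trading a change of $\beta$ for a current--current coupling is the analogue, for one species of charges, of Coleman's correspondence \cite{Co}. Hastings \cite{Ha} gave a formal mapping of the plasma to fermions coupled to a gauge field, and suggested that the expansion about $\beta=2$ may converge. Lemma \ref{anomaly} is a form of the chiral anomaly \cite{Qu}. The first step of Appendix \ref{appB} follows the treatment of determinants in the Yukawa model \cite{Se}.

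Equation \eqref{SD}, with one explicit line for each vertex, is a Wick ordered version of the representation of Feldman, Kn\"orrer and Trubowitz \cite{FKT}. It is pointed out in \cite{SW} that this representation only needs an invertible operator, not a contraction. We use exactly this freedom. Finding poles by perturbing a ladder is the Bethe--Salpeter method of constructive field theory \cite{SZ}.

Our result is confined to a neighbourhood of $\beta=2$, whose size we have not estimated, and to the state obtained with periodic boundary conditions. It does not exclude further changes in the decay at other temperatures, and it does not reach the Laughlin values $\beta=4,6,\dots$.

\appendix

\section{Proof of Lemma \ref{anomaly}}\label{appA}

Let $\Xi(t)$ be the determinant in the lemma, for the pair $(ta,tb)$. By \eqref{basis} it is entire of order at most $2$, and $\Xi(0)=1$.

\emph{The zeros.} The operator $D-ta$ is surjective, because it is conjugate to $D-ta_0$ and $(D-ta_0)(D-ta_0)^*\ge1$. Likewise $D^*-tb$ is injective with closed range. Now $\cD-t\cA$ maps the subspace $\{\psi_1=0\}$ of its domain into $\operatorname{ran}(D^*-tb)\oplus0$, and the subspace $\{(D-ta)\psi_1=0\}$ into $L^2\oplus0$. These subspaces depend holomorphically on $t$, so $\cD-t\cA$ is block triangular in local holomorphic frames. Two of its three diagonal blocks are invertible. The third is the natural map
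\[
\ker(D-ta)\to L^2/\operatorname{ran}(D^*-tb),
\]
whose determinant in our bases is $\Xi(t)$.

The multiplicity of a singular point of a holomorphic Fredholm family is unchanged by invertible holomorphic factors \cite{GS}. For $1-tK$ it is the algebraic multiplicity of the eigenvalue $1/t$; for a matrix it is the order of the zero of the determinant. Hence ${\det}_3(1-tK)$ is the canonical product of genus $2$ over the zeros of $\Xi$. By Hadamard's factorization theorem,
\[
\Xi(t)={\det}_3(1-tK)\,e^{tX_1+t^2X_2},
\]
where $X_1,X_2$ are the first Taylor coefficients of $\log\Xi$.

\emph{The coefficients.} We have $\Xi(t)=\det(Pe^{tb_0D}e^{t\varphi}e^{ta_0D^*}P)$ on $\ker D$. Since $P\varphi D^*P=P(\partial\varphi)P$ and $PD\varphi P=P(\db\varphi)P$, we get $X_1=\Tr\varphi P$ and
\[
X_2=\tfrac12\Tr P\varphi(1-P)\varphi+\Tr P(a_0\partial\varphi+b_0\db\varphi)+Na_0b_0 .
\]
On the other hand,
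\[
\Tp K^2=\Tp(aS)^2+\Tp(bS^*)^2-2\Tr bGaP .
\]
Put $U=u+a_0D^*$ and $U'=v+b_0D$, so that $a=[D,U]$ and $b=[U',D^*]$. Then
\begin{align}
\Tr bGaP&=\Tr PU'(1-P)UP\nonumber\\
&=\Tr Pv(1-P)u+\Tr P(a_0\partial v+b_0\db u)+Na_0b_0.\label{mixed}
\end{align}
The commutation relation gives $[D^*,S]=S^2$, and therefore
\[
SaS=[u,S]+a_0S^2-PUS .
\]
The planar kernel of $S^2$ is $P(z,z')\bar\zeta/\zeta$.

The principal value of $(SaS)(z,z)$ equals the limit of the averages of $(SaS)(z,z')$ over small circles centred at $z$. To see this, freeze the smooth factors of the integrand at $z$, and use $\int_{|y|<1}dy/(y(z'-y))=\pi\bar z'/z'$, which has average zero. This limit is $\partial u/\pi$ for $[u,S]$, and $\sum_{\lambda\ne0}(\bar\lambda/\lambda)p_\lambda$ for $S^2$. By \eqref{images}, the integral of the latter against $a$ is $-\Tr P\partial u$. Finally,
\[
\Tr aPUS=\Tr PU(1-P)UP=\Tr Pu(1-P)u+a_0\Tr P\partial u .
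\]
Thus
\begin{equation}\label{pure}
-\Tp(aS)^2=\Tr Pu(1-P)u+2a_0\Tr P\partial u-\frac1{4\pi}\int(\nabla u)^2 .
\end{equation}
The formula for $b$ follows by complex conjugation. Together, \eqref{mixed} and \eqref{pure} give
\[
X_2=-\tfrac12\Tp K^2+\frac1{8\pi}\int\big((\nabla u)^2+(\nabla v)^2\big).
\]
The lemma follows, since $\frac1{4\pi}\int\nabla u\cdot\nabla v=\frac1\pi\int ab-Na_0b_0$. \qed

\section{Proof of Lemma \ref{detbound}}\label{appB}

We may assume that $1-K$ is invertible. The bound then removes the possible singularities. We write $\|\cdot\|_p$ for the Schatten norms of operators.

\subsection{Smeared fields}

Choose a dyadic $r_\Delta\le1$ comparable to $c_0/(1+|\cA|_\Delta)$, with $c_0$ small. Split
\[
K=K_1+K_2,\qquad K_1=\sum_\Delta1_\Delta\cA\,\cS^{r_\Delta}.
\]
In the gauge centred at $\Delta$, the shell $1_\Delta(\cS^r-\cS^{r/2})$ has range $r$ and derivatives of order $j$ of size $O(r^{-1-j})$. Its operator norm is $O(r)$ and its Hilbert--Schmidt norm is $O(1)$, so its $3$--norm is $O(r^{1/3})$. It consists of $O(r^{-2})$ blocks on squares of side $r$. Each has trace norm $O(r)$, by scaling and Fourier expansion. So the trace norm of the shell is $O(1/r)$. Also $\|1_\Delta C\|_1\le c$.

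Sum over dyadic $r$. Divide the cells into a bounded number of classes, within which the terms of $K_1$ are orthogonal. For $c_0$ small we get
\[
\|K_1\|\le\tfrac12,\qquad\|K_1\|_3^3\le c|\cA|^2,\qquad\|K_2\|_1\le c(|\cA|^2+M).
\]
We also have $|\Tp K_1^2|\le c|\cA|^2$. Indeed, for $z\in\Delta$ the region $|z-z'|>\operatorname{dist}(z,\partial\Delta)$ gives a logarithm that is integrable in $z$. In the remaining disc both cutoffs are the same radial function. The terms that are not absolutely integrable there are $a(z)a(z')/\zeta^2$ and $b(z)b(z')/\bar\zeta^2$. Their angular integrals vanish if $a,b$ are frozen at $z$, and the error is integrable.

Put $K_3=K_2(1-K_1)^{-1}$, so that $1-K=(1-K_3)(1-K_1)$. Then
\[
{\det}_3(1-K)\,e^{-\frac12\Tp K^2}
={\det}_3(1-K_1)\,\det(1-K_3)\,e^{\Tr K_2-\frac12\Tp K_1^2},
\]
and $|{\det}_3(1-K_1)|\le e^{c\|K_1\|_3^3}$. For all $d$,
\[
\big\|\det(1-K_3)\,{\textstyle\bigwedge^d}(1-K_3)^{-1}\big\|\le e^{\|K_3\|_1}.
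\]
In finite dimension the left side is the product of all but the $d$ smallest singular values of $1-K_3$, and the general case follows by approximation. Hence, for arbitrary $\phi_i,\phi'_j\in L^2$,
\begin{equation}\label{wedge}
\big|J(\cA)\det\big(\langle\phi_i,\cS_\cA\phi'_j\rangle\big)_{i,j\le d}\big|
\le e^{c(|\cA|^2+M+d)}\,\|\phi_1\wedge\dots\wedge\phi_d\|\,\|\phi'_1\wedge\dots\wedge\phi'_d\|.
\end{equation}

\subsection{The densities}

The second row of $(\cD-\cA)\cS_\cA=1$ shows that $(\cS_\cA\phi)_1$ is annihilated by $D-a$ wherever the second component of $\phi$ vanishes. The adjoint statement holds with $\bar b$. So, in the determinant of the lemma, evaluation at $z_i$ can be replaced by any $L^2$ functional of the first component that agrees with it on local solutions.

Take a grid of squares with side in $[\frac1{20},\frac1{10}]$, dividing $L$ on the torus. Consider a square with centre $y\in\Delta$ that contains the points $z_1,\dots,z_d$. On the unit disc about $y$, every solution is a holomorphic function times
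\[
\pi P(z,y)\exp\Big(\frac1\pi\int_{|z'-y|<1}\frac{a(z')\,dz'}{z-z'}\Big).
\]
The modulus of this factor varies over the disc by a ratio of at most $e^{1/2+4|\cA|_\Delta}$. We represent evaluation of the holomorphic function by the Bergman kernel $k_z$ of the disc.

The product $k_{z_1}\wedge\dots\wedge k_{z_d}$ is the conjugate Vandermonde determinant times the wedge product of the successive divided differences. On the circle $|z-y|=\frac12$ we have $\|k_z\|\le1$. By Cauchy's formula, the divided difference of order $j$ has norm at most $2\cdot4^j$. So the two wedge products belonging to this square contribute at most
\[
c^d\,e^{8d|\cA|_\Delta}\prod_{i<j\le d}\big(4|z_i-z_j|\big)^2
\le c^d\,e^{64|\cA|_\Delta^2}\prod_{i<j\le d}4|z_i-z_j| .
\]
Here we used $4|z_i-z_j|\le e^{-1/2}$ and $8d|\cA|_\Delta\le d^2/4+64|\cA|_\Delta^2$.

The norm of a wedge product of vectors is at most the product of the norms of its groups. Thus \eqref{wedge} gives the bound of the lemma, but with a factor $4|z_i-z_j|<1$ for each pair in a common square. Take the geometric mean over all translates of the grid. A pair at distance at most $1/40$ shares a square for at least a quarter of them. This completes the proof. \qed

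\end{document}
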